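\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{Minimal codimension one foliations with pairwise non-homeomorphic leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}

\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\sm}{\smallsetminus}

\begin{document}
\maketitle

\begin{abstract}
In every dimension at least four there is a closed manifold with a real
analytic codimension one foliation whose leaves are all dense and have
pairwise non-isomorphic fundamental groups. This answers a question of Ghys
in the highest regularity and the lowest possible dimension. The examples
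known before were exceptional minimal sets of class $C^r$, $r<2$. Moreover,
every closed connected manifold of dimension at least four with zero Euler
characteristic has a minimal $C^\infty$ codimension one foliation in which no
homotopy type is shared by uncountably many leaves.

\medskip
\noindent{\bf keywords:} codimension one foliation, minimal foliation,
generic leaf, topology of leaves, graph manifold
\end{abstract}

CONTENTS

1. Introduction

2. Definitions and statements of results

3. Leaves that record an irrational rotation

4. Closing up the foliation

5. The fundamental group determines the graph

6. Filling linear holes

References.

\section{Introduction}

A foliation is {\bf minimal} if all its leaves are dense. Each leaf then
passes arbitrarily close to every other one, and it is natural to ask whether
most leaves have the same topology. For two-dimensional leaves they do. Ghys
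\cite{G} proved that in a compact lamination by oriented surfaces almost every
non-compact leaf, for a harmonic measure, is one of six surfaces. Cantwell and
Conlon \cite{CC} proved the analogous theorem for a residual set of leaves of a
minimal lamination.

Ghys also showed that the theorem fails for leaves of higher dimension. He
built a smooth foliation of codimension two with a minimal set whose
$4$-dimensional leaves are pairwise non-homeomorphic, and he asked whether this
can happen in codimension one \cite[pp.~396--399]{G}. Meni\~no Cot\'on
\cite{Men} gave a positive answer in class $C^r$ for each $r<2$, with an
exceptional minimal set of $5$-dimensional leaves. His construction uses a
Denjoy diffeomorphism, so it cannot be made $C^2$, and the foliation is not
minimal. Our main result removes both restrictions and lowers the dimension of
the leaves to three.

\begin{thm}\label{main}
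For every $n\geq 3$ there is a closed $(n+1)$-manifold with a minimal,
transversely oriented, real analytic foliation of codimension one whose leaves
have pairwise non-isomorphic fundamental groups. In particular no two distinct
leaves are homeomorphic, or even homotopy equivalent.
\end{thm}

The bound $n\geq3$ is optimal by \cite{CC}. If we ask only for $C^\infty$
smoothness and allow countably many repetitions, the ambient manifold can be
arbitrary.

\begin{thm}\label{every}
Every closed connected smooth manifold $M$ with $\dim M\geq 4$ and $\chi(M)=0$
has a minimal $C^\infty$ foliation of codimension one such that, for each group
$G$, at most countably many leaves have fundamental group isomorphic to $G$.
\end{thm}

In such a foliation the union of the leaves of any one homotopy type is meagre
and has Lebesgue measure zero. Theorem \ref{every} applies, for example, to
$S^5$, which has no analytic foliation of codimension one \cite{H}. We do not
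know whether ``countably many'' can be replaced by ``one'' on every $M$.

As in \cite{G} and \cite{Men}, the fundamental group of a leaf records a
bi-infinite sequence of two symbols. Our sequence tells whether the successive
points of an orbit of an irrational rotation lie in an open set $J$. The
difficulty is that the symbol jumps at $\partial J$, whereas a compact piece of
a leaf without holonomy lifts unchanged to all nearby leaves. In \cite{Men} the
jumps are hidden in the gaps of a Cantor set. Here each symbol is carried by a
{\em non-compact} piece of the leaf. The pieces with parameter in $J$ contain a
marker, which escapes to infinity as the parameter tends to $\partial J$. This
can be done analytically and leaves no gaps.

Section \ref{defs} states the two auxiliary theorems that we need. The basic
foliation is built in Section \ref{core}, and Theorems \ref{main} and
\ref{every} are deduced in Section \ref{close}. The auxiliary theorems are
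proved in Sections \ref{groups} and \ref{fill}. Theorem \ref{every} relies on
Meigniez's existence theorem for minimal foliations and on one of his filling
lemmas \cite{Mei}. Theorem \ref{main} uses neither.

\section{Definitions and statements of results}\label{defs}

A family of subgroups $H_j$ of a group is {\bf malnormal} if
$H_j\cap xH_kx^{-1}$ is trivial except when $j=k$ and $x\in H_j$. We use two
standard examples. The first is the family of boundary subgroups of an
orientable surface, compact or not, whose boundary consists of circles and
whose fundamental group is non-abelian. The second is the family of cusp
subgroups of an orientable hyperbolic $3$-manifold of finite volume.

\begin{defn}
A {\bf flip manifold} is a connected $3$-manifold $\Lambda$ without boundary,
cut by a non-empty locally finite family of disjoint two-sided tori into
connected pieces of the following two kinds.
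\begin{enumerate}
\item A {\bf Seifert piece} is a product $S\times S^1$, where $S$ is an
orientable surface with non-abelian fundamental group whose boundary is a
non-empty union of circles. Its {\bf rank} is the rank, possibly infinite, of
the free group $\pi_1(S)$.
\item A {\bf malnormal piece} is a $3$-manifold whose boundary tori are
$\pi_1$-injective and give a malnormal family of subgroups.
\end{enumerate}
Where two Seifert pieces meet they must be glued by a {\bf flip}, that is, a
map exchanging the boundary circle of the surface with the factor $S^1$.
\end{defn}

This extends the flip manifolds of Kapovich and Leeb \cite{KL}. By van Kampen's
theorem each piece is $\pi_1$-injective. For a Seifert piece $v=S\times S^1$ we
write
$$G_v=\pi_1(S)\times\langle z_v\rangle\subset\pi_1(\Lambda)$$
for its group, which is defined up to conjugacy. Its center is
$\langle z_v\rangle$, so the isomorphism class of $G_v$ determines the rank.

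\begin{defn}
Form the graph with a vertex for each Seifert piece of $\Lambda$, labelled by
its rank, and an edge for each torus along which two Seifert pieces meet. We
denote by $\Gamma(\Lambda,v)$ the component of this graph containing $v$, with
$v$ as its base point. Isomorphisms of such graphs are required to preserve
labels and base points.
\end{defn}

\begin{thm}\label{rigid}
Let $v$ and $v'$ be Seifert pieces of flip manifolds $\Lambda$ and $\Lambda'$,
and let $H$ and $H'$ be any groups.
\begin{enumerate}
\item The centralizer of $z_v$ in $\pi_1(\Lambda)*H$ is $G_v$.
\item If an isomorphism $\pi_1(\Lambda)*H\to\pi_1(\Lambda')*H'$ takes $G_v$
onto $G_{v'}$, then $\Gamma(\Lambda,v)\cong\Gamma(\Lambda',v')$.
\item If all pieces of $\Lambda$ are Seifert, then the centralizer of a
non-trivial element of $\pi_1(\Lambda)$ is either abelian or conjugate to the
group of a piece.
\end{enumerate}
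\end{thm}

The proof adapts the classical description of centralizers in graph manifold
groups \cite{JS}.

Put $\TT=\R/\Z$. Below, $u$, $\lambda$ and $t$ are coordinates of period $1$ on
$\partial D^2$, $S^1$ and $\TT$.

\begin{defn}
A {\bf linear hole} is a copy of $D^2\times S^1\times\TT$ together with the
foliation of its boundary by tori defined by a form $dt-a\,du-b\,d\lambda$,
with $a$ and $b$ rational. A {\bf filling} is a $C^\infty$ extension of this
foliation to the whole hole, transverse to the boundary, such that every leaf
meets the boundary.
\end{defn}

A linear change of coordinates on $S^1\times\TT$ takes $dt-b\,d\lambda$ to a
rational multiple of $dt$. So we may assume $b=0$ when convenient.

\begin{thm}\label{filling}
Every linear hole has a filling whose leaves are all malnormal pieces.
\end{thm}

A foliation transverse to the boundary is a product in a collar. Hence two such
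foliations can be glued by any diffeomorphism that matches their boundary
foliations.

Let $\mathcal D$ be the group of increasing $C^\infty$ diffeomorphisms of $\R$
that commute with integer translations, and let $T_a\in\mathcal D$ be the
translation by $a$. The {\bf suspension} of a homomorphism
$\pi_1(Y)\to\mathcal D$ is a foliation of a circle bundle over $Y$, transverse
to the fibers. Its leaves are the covers of $Y$ associated with the orbits in
$\TT$. Since $\mathcal D$ is contractible, the bundle is $Y\times\TT$, and the
suspensions of conjugate homomorphisms differ by a fiber-preserving isotopy.

\section{Leaves that record an irrational rotation}\label{core}

In this section we construct an analytic foliation of a compact $4$-manifold
$W\subset S^3\times\TT$ whose complement is a union of linear holes.

\medskip\noindent{\bf The circle maps.}
Let ${\rm PSL}_2(\R)$ act projectively on $\R/\frac13\Z$, with ${\rm PSO}(2)$
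acting by rotations. Let $P$ be the group of all lifts of these maps to $\TT$.
It consists of analytic diffeomorphisms. It contains the rotations, in
particular $\sigma(t)=t+\frac12$, and the flow $g^s$ of the vector field
$\sin(6\pi t)\,\partial_t$. We also regard $g^s$ as a flow on $\R$, and we put
$g=g^1$. Since the vector field changes sign under $T_{1/2}$,
\begin{equation}\label{anti}
T_{1/2}\,g^s=g^{-s}\,T_{1/2}.
\end{equation}
The orbits of the group $\langle\sigma,g\rangle$ on $\TT$ are infinite, except
for those of the multiples of $\frac16$, which have two points. The orbit of
$t$ meets $(0,\frac16)$ if and only if $t$ belongs to
$$J=\left(0,\tfrac16\right)\cup\left(\tfrac12,\tfrac23\right).$$

\begin{lem}\label{invol}
There are conjugates $\sigma_1,\sigma_2,\sigma_3$ of $\sigma$ in $P$ such that
$r=\sigma_1\sigma_2\sigma_3$ is an irrational rotation.
\end{lem}

\begin{proof}
The involutions of ${\rm PSL}_2(\R)$ form one conjugacy class, which contains
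the image of $\sigma$. They are represented by one sheet of the hyperboloid of
matrices of trace $0$ and determinant $1$. On traceless matrices,
${\rm tr}(X_1X_2X_3)$ is a non-zero alternating trilinear form. The sheet is
connected and spans the traceless matrices, so on triples from it this form
takes all values in some interval having $0$ as an end point. Choose a triple
for which the value is $2\cos\pi\theta$ with $\theta$ irrational. After a
simultaneous conjugation its product is an irrational rotation of
$\R/\frac13\Z$. Lift each of the three involutions to a conjugate of $\sigma$.
The product of the lifts covers an irrational rotation, and so is one.
\end{proof}

Choose lifts $\tilde\sigma_i\in\mathcal D$ of the $\sigma_i$ that are conjugate
to $T_{1/2}$.

\medskip\noindent{\bf A link exterior.}
Let $Q(b)$ be the sphere with $b$ open disks removed. For $b\geq3$ we can
{\bf insert} $Q(b)\times S^1$ into a solid torus $D^2\times S^1$, as follows. A
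collar of the boundary of the solid torus is the product of the annulus
$[\frac12,1]\times S^1$ with the circle $\partial D^2$. Remove $b-2$ disks from
this annulus. This gives a copy of $Q(b)\times S^1$ that contains the boundary
of the solid torus, with the two circle factors flipped. Its complement
consists of $b-1$ solid tori. We call its boundary torus
$\partial D^2\times S^1$ the outer one.

Start with a standard solid torus $D^2\times S^1\subset S^3$. Remove four disks
$D_j$ from $D^2$, obtaining
$$C=Q(5)\times S^1.$$
Into the four solid tori $D_j\times S^1$ insert
$$A_i=Q(i+5)\times S^1\quad(i=1,2,3),\qquad B=Q(5)\times S^1.$$
The complement of $Y=C\cup A_1\cup A_2\cup A_3\cup B$ in $S^3$ is a union of
solid tori.

\medskip\noindent{\bf The suspension.}
Generate $\pi_1(Q(b))$ by boundary loops $\partial_0,\dots,\partial_{b-1}$ with
product $1$, where $\partial_0$ corresponds to the outer torus. Define
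$\rho:\pi_1(Y)\to\mathcal D$ to be trivial on $C$ and on all the factors $S^1$,
and as follows on the other generators.
\begin{itemize}
\item On $A_i$, send $\partial_1$ to $\tilde\sigma_i$, send $\partial_2$ to
$\tilde\sigma_i^{-1}$, and send the other $\partial_j$ to the identity.
\item On $B$, send $(\partial_0,\dots,\partial_4)$ to
$(1,T_{1/2},h^{-1},h,T_{-1/2})$, where $h=g^{-1/2}T_{1/2}\,g^{1/2}$.
\end{itemize}
The definitions agree on the four gluing tori, where $\rho$ is trivial. By
(\ref{anti}) we have $h=g^{-1}T_{1/2}$. So on $B$ we get
$\rho(\partial_1\partial_2)=g$, and the holonomy group of $B$ on $\TT$ is
$\langle\sigma,g\rangle$.

The suspension of $\rho$ is an analytic foliation of an analytic manifold
diffeomorphic to $Y\times\TT$. Over $C$ it is the product foliation, with
leaves $C_t=C\times\{t\}$. Each boundary torus of $Y$ has holonomy in a
conjugate of $\langle T_{1/2}\rangle$. Therefore the components of
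$(S^3\sm\Int Y)\times\TT$ are linear holes.

\medskip\noindent{\bf The marker.}
The part of the suspension over $B$ is $N\times S^1$, where $N$ is the
$3$-dimensional suspension over $Q(5)$. The class $\partial_1\partial_2$ is
represented by a simple closed curve in the interior of $Q(5)$. Choose an
annular neighborhood of this curve. Parametrize $(0,\frac16)$ by the time
$\tau\in\R$ of the flow $g^s$, so that $g$ becomes $\tau\mapsto\tau+1$. The
part of $N$ over the annulus with fiber coordinate in $(0,\frac16)$ is
$$\big(\R\times(-1,1)\times\R\big)\big/\,(x,y,\tau)\sim(x+1,y,\tau+1),$$
with leaves $\tau={\rm const}$. It contains the solid torus
$$U=\{(x-\tau)^2+y^2\leq\tfrac14\},$$
which is foliated by meridian disks. The leaf of $N$ corresponding to the orbit
of $t$ meets $U$ if and only if $t\in J$.

The set $U\times S^1$ is $(D^2\times S^1)\times\R/\Z$ with the product
foliation. Insert $K=Q(3)\times S^1$ into $D^2\times S^1$. The rest of
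$D^2\times S^1$ consists of two solid tori, and their products with $\R/\Z$ are
two more linear holes. Remove the interiors of these two holes from
$Y\times\TT$, and call the resulting foliated manifold $W$.

\medskip\noindent{\bf The leaves.}
Every leaf of $W$ contains some $C_t$. It is a union of Seifert pieces glued by
flips, and these pieces are of the following types.
\begin{itemize}
\item The pieces $C_t$, of rank $4$. Each is adjacent to exactly one piece over
each of $A_1$, $A_2$, $A_3$ and $B$.
\item Pieces over $A_i$. Each is the product of $S^1$ with a connected double
cover of $Q(i+5)$, and so has rank $2i+7$, that is, $9$, $11$ or $13$. Such a
piece is adjacent to exactly two pieces of rank $4$, namely $C_t$ and
$C_{\sigma_i(t)}$ for some $t$.
\item Pieces over $B$. Each is the product of $S^1$ with a leaf of
$N\sm\Int U$, and has rank $7$ or $\infty$. The one adjacent to $C_t$ is also
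adjacent to $C_{\sigma(t)}$.
\item Copies of $K$, of rank $2$. The piece over $B$ adjacent to $C_t$ has such
a neighbor if and only if $t\in J$.
\end{itemize}
In particular, the leaf that contains $C_t$ contains $C_{r^k(t)}$ for all
$k\in\Z$.

\begin{lem}\label{code}
Let $W$ be enlarged to a closed foliated manifold by attaching to each
component of $\partial W$ a foliated manifold whose leaves are malnormal
pieces, or Seifert pieces of rank $6$ with one boundary torus, glued by flips.
Let $\Lambda_t$ be the leaf containing $C_t$. If
$\Gamma(\Lambda_t,C_t)\cong\Gamma(\Lambda_{t'},C_{t'})$, then
$\Lambda_t=\Lambda_{t'}$.
\end{lem}

\begin{proof}
Suppose the isomorphism takes a vertex $C_s$ to $C_{s'}$. The vertex $C_s$ has
exactly one neighbor of rank $2i+7$, and the only other neighbor of rank $4$ of
the latter is $C_{\sigma_i(s)}$. So the isomorphism takes $C_{\sigma_i(s)}$ to
$C_{\sigma_i(s')}$. By induction it takes $C_{r^k(t)}$ to $C_{r^k(t')}$ for
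every $k\in\Z$.

Now $s\in J$ if and only if the neighbor of $C_s$ of rank $7$ or $\infty$ has a
neighbor of rank $2$. Hence
$$r^k(t)\in J\iff r^k(t')\in J\qquad\mbox{for all }k\in\Z.$$
Thus $J$ and its translate $J+t-t'$ contain the same points of the dense set
$\{r^k(t)\}$. Each of them is a union of two open arcs with disjoint closures,
so if they were different their symmetric difference would contain an interval.
Therefore $J+t-t'=J$, which forces $t'=t$ or $t'=\sigma(t)$. In both cases
$C_t$ and $C_{t'}$ lie in the same leaf.
\end{proof}

\section{Closing up the foliation}\label{close}

Here we prove Theorems \ref{main} and \ref{every}, assuming Theorems
\ref{rigid} and \ref{filling}.

\medskip\noindent{\bf Proof of Theorem \ref{main}.}
First let $n=3$. Each component of $\partial W$ is analytically a product
$T^2\times\R/\Z$, whose leaves $T^2\times\{*\}$ are boundary tori of Seifert
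pieces. This is clear where the holonomy is trivial. Where the holonomy is
conjugate to $\sigma$, the component is the product of $S^1$ with
$(\R\times\TT)/(u,t)\sim(u+1,t+\frac12)$, and $(\frac u2-t,\,2t)$ are product
coordinates on the second factor. These product structures extend to analytic
collars.

Let $\Sigma$ be the compact orientable surface of genus $3$ with one boundary
circle. Its fundamental group is free of rank $6$. To each component of
$\partial W$ attach $(\Sigma\times S^1)\times\R/\Z$ with its product foliation,
using a flip in each leaf. We obtain a closed $4$-manifold with a transversely
oriented analytic foliation $\F$. Its leaves are flip manifolds all of whose
pieces are Seifert.

Every leaf contains some $C_t$, hence all the $C_{r^k(t)}$, so its closure
contains $C\times\TT$. This closure is saturated and $C\times\TT$ meets every
leaf. Hence $\F$ is minimal.

Let $\Lambda$ and $\Lambda'$ be leaves and let
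$\phi:\pi_1(\Lambda)\to\pi_1(\Lambda')$ be an isomorphism. Choose a piece
$v=C_t$ of $\Lambda$. By Theorem \ref{rigid}(1), $\phi(G_v)$ is a non-abelian
centralizer. By Theorem \ref{rigid}(3) we may compose $\phi$ with an inner
automorphism so that $\phi(G_v)=G_{v'}$ for a piece $v'$ of $\Lambda'$. This
piece has rank $4$, so $v'=C_{t'}$ for some $t'$. Theorem \ref{rigid}(2) and
Lemma \ref{code} now give $\Lambda=\Lambda'$.

For $n>3$ take the product with the torus $T^{n-3}$, with leaves
$\Lambda\times T^{n-3}$. A central element of $\pi_1(\Lambda)$ lies in the
center of every $G_v$, by Theorem \ref{rigid}(1). The centers of two pieces
glued by a flip meet trivially, so $\pi_1(\Lambda)$ has trivial center. Hence
$\pi_1(\Lambda)$ is the quotient of $\pi_1(\Lambda\times T^{n-3})$ by its
center, and the conclusion follows from the case $n=3$. \hfill$\Box$

\medskip\noindent{\bf Proof of Theorem \ref{every}.}
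Fill the holes of $W$ by Theorem \ref{filling}. This gives a $C^\infty$
foliation $\G$ of $S^3\times\TT$. Every leaf of $\G$ is the leaf $\Lambda_t$
through some $C_t$, and is a flip manifold. Remove from $S^3\times\TT$ the
product of $\TT$ with a small open ball in the interior of $C$. What remains is
a foliation $\G^\circ$ of $D^3\times\TT$ that induces the product foliation by
spheres on the boundary. Its leaves $\Lambda_t^\circ$ all meet the boundary,
and $\pi_1(\Lambda_t^\circ)=\pi_1(\Lambda_t)$.

Let $\dim M=n+1$. We next define a foliation $\G_n$ of $D^n\times\TT$ with the
same properties. Put $\G_3=\G^\circ$. For $n\geq4$ embed $D^3\times S^{n-3}$ in
the interior of $D^n$ in the standard way. The closure $E$ of its complement is
simply connected, because the core sphere has codimension $3$. Foliate
$D^3\times S^{n-3}\times\TT$ by the leaves $\Lambda_t^\circ\times S^{n-3}$, and
$E\times\TT$ as a product. A leaf of the resulting foliation $\G_n$ is obtained
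from $\Lambda^\circ_t\times S^{n-3}$ by attaching a copy of $E$ to each
boundary component $S^2\times S^{n-3}$. Its boundary is a non-empty union of
spheres $S^{n-1}$, and its fundamental group is $\pi_1(\Lambda_t)$. (When $n=4$
the copies of $E$ kill the factor $\pi_1(S^1)$.)

Meigniez proved that every closed connected manifold of dimension at least $4$
with zero Euler characteristic has a minimal, transversely oriented $C^\infty$
foliation of codimension one \cite[Theorem A and its corollary]{Mei}. Let
$\F_0$ be such a foliation of $M$. It has a closed transversal. Replacing this
curve if necessary by a nearby embedded one that runs twice around it, we may
assume that it has a tubular neighborhood $D^n\times\TT$ foliated as a product.
Replace $\F_0$ by $\G_n$ in this tube, and call the new foliation $\F$.

Removing the open tube deletes disjoint open balls from each leaf of $\F_0$.
What is left of the leaf is connected, and is dense in the complement of the
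tube. Every leaf of $\F$ contains one of these punctured leaves. So its closure
contains the complement of the tube, which meets every leaf of $\F$. Hence $\F$
is minimal.

Each leaf $L$ of $\F$ contains the leaf of $\G_n$ that comes from some
$\Lambda_t$. Choose such a $t=t(L)$. The boundary of this leaf of $\G_n$
consists of simply connected spheres, so
$$\pi_1(L)=\pi_1(\Lambda_{t(L)})*H_L$$
for some group $H_L$. Let $z_L$ and $G_L$ be the element $z_v$ and the group
$G_v$ of the piece $v=C_{t(L)}$.

Suppose there are isomorphisms $\phi_L:\pi_1(L)\to G$ for uncountably many
leaves $L$. The group $G$ is countable, so $\phi_L(z_L)=\phi_{L'}(z_{L'})$ for
two distinct leaves $L$ and $L'$. By Theorem \ref{rigid}(1), the isomorphism
$\phi_{L'}^{-1}\phi_L$ takes $G_L$ onto $G_{L'}$. By Theorem \ref{rigid}(2) and
Lemma \ref{code}, $\Lambda_{t(L)}=\Lambda_{t(L')}$. Then $L=L'$, a
contradiction. \hfill$\Box$

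\section{The fundamental group determines the graph}\label{groups}

This section contains the proof of Theorem \ref{rigid}. The group
$\pi=\pi_1(\Lambda)$ acts without inversions on the Bass--Serre tree $\T$ of
the decomposition of $\Lambda$ into pieces \cite{Se}. We now write $G_x$ for
the stabilizer of a vertex or an edge $x$ of $\T$. A vertex is called Seifert
or malnormal according to the kind of its piece, and $z_v$ generates the center
of $G_v$ when $v$ is Seifert. We use three facts.
\begin{enumerate}
\item[(a)] If $v$ is Seifert, then $z_v$ fixes each of the infinitely many
edges at $v$, and the stabilizers of two distinct edges at $v$ intersect in
$\langle z_v\rangle$. This follows from the malnormality of the boundary
subgroups of the surface.
\item[(b)] If $v$ is malnormal, the stabilizers of two distinct edges at $v$
intersect trivially.
\item[(c)] If $v$ and $w$ are adjacent Seifert vertices, then $z_v$ and $z_w$
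form a basis of the stabilizer $\Z^2$ of the edge $vw$.
\end{enumerate}
The fixed set $\Fix(y)$ of an element $y\in\pi$ is empty or a subtree, and it
is preserved by the centralizer $Z(y)$.

\begin{lem}\label{central}
Let $v$ be a Seifert vertex and let $1\neq y\in G_v$.
\begin{enumerate}
\item If $y\in\langle z_v\rangle$, then $\Fix(y)$ is the union of the edges at
$v$, and $Z(y)=G_v$.
\item If $y$ lies neither in $\langle z_v\rangle$ nor in $\langle z_w\rangle$
for a Seifert neighbor $w$ of $v$, then $\Fix(y)$ is a vertex or an edge, and
$Z(y)$ is abelian.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By (a), $y$ fixes every edge $vw$. It fixes no other edge at $w$. This
follows from (b) if $w$ is malnormal, and from (a) and (c) if $w$ is Seifert.
So $\Fix(y)$ is the star of $v$. Then $Z(y)$ fixes the center $v$ of this star,
which gives $Z(y)\subset G_v$. The reverse inclusion is clear.

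(2) If $y$ fixes no edge at $v$, then $\Fix(y)=\{v\}$. So $Z(y)$ is the
centralizer of a non-central element in the product $G_v$ of a free group with
$\Z$, and is abelian. If $y$ fixes an edge $e=vw$, then by (a) and (b) it fixes
no other edge at $v$ or at $w$. So $\Fix(y)=e$ and $Z(y)\subset G_e\cong\Z^2$.
\end{proof}

By part (1), distinct Seifert vertices have distinct stabilizers.

\medskip\noindent{\bf Proof of Theorem \ref{rigid}.}
In a free product $\pi*H$, an element that conjugates a non-trivial element of
$\pi$ into $\pi$ belongs to $\pi$. In particular the non-trivial elements of
$\pi$ have the same centralizers in $\pi*H$ as in $\pi$. So (1) follows from
Lemma \ref{central}.

For (2), let $\phi$ be the given isomorphism, and regard $v$ and $v'$ as
vertices of the trees $\T$ and $\T'$. Let $\T_v$ be the component containing
$v$ of the subgraph of $\T$ spanned by the Seifert vertices, and define
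$\T'_{v'}$ in the same way. Let $x$ be a Seifert vertex. By Lemma
\ref{central}, the non-abelian centralizers of the non-trivial elements of
$G_x$ are exactly $G_x$ and the groups $G_w$, where $w$ runs over the Seifert
neighbors of $x$. This description is preserved by isomorphisms. By induction
on the distance from $v$, there is therefore an isomorphism of trees
$\psi:\T_v\to\T'_{v'}$ such that
$$\phi(G_x)=G_{\psi(x)}\qquad\mbox{for all vertices $x$ of $\T_v$}.$$
In particular $\psi$ preserves ranks.

Let $\Pi\subset\pi*H$ be the group of elements that permute, by conjugation,
the stabilizers of the vertices of $\T_v$. By the first sentence of the proof
$\Pi\subset\pi$, so $\Pi$ is the stabilizer of $\T_v$ in $\pi$. Hence
$\T_v/\Pi=\Gamma(\Lambda,v)$. The isomorphism $\phi$ takes $\Pi$ onto the
corresponding group $\Pi'$, and $\psi$ is equivariant. Passing to quotients
gives $\Gamma(\Lambda,v)\cong\Gamma(\Lambda',v')$.

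For (3), suppose that all vertices are Seifert and let $y\neq1$. If $y$ fixes a
vertex, Lemma \ref{central} gives the conclusion. That lemma also shows that no
non-trivial element fixes a line of $\T$ pointwise. If $y$ fixes no vertex,
then $Z(y)$ acts by translations on the axis of $y$. This action is faithful,
so $Z(y)$ is cyclic. \hfill$\Box$

\section{Filling linear holes}\label{fill}

To prove Theorem \ref{filling} we first fill the hole with no control on the
leaves, and then shield the boundary from this filling by a hyperbolic
manifold. A diffeomorphism of $\TT$ supported in a proper arc will be
identified with its lift to $\mathcal D$ that has fixed points. The following
is the round case, with $r=1$, of the lemma on ``bracketted compressible
monodromy'' in Section 2.3 of the arXiv version of \cite{Mei}. It refines a
construction of Thurston \cite{T2}.

\begin{lem}[Meigniez]\label{meig}
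Let $\alpha$ and $\beta$ be $C^\infty$ diffeomorphisms of $\TT$ supported in a
closed arc, and let $\psi\neq{\rm id}$ be one supported in a disjoint closed
arc. Consider the suspension on $\partial D^2\times S^1\times\TT$ with holonomy
$[\alpha,\beta]$ along $\partial D^2$ and $\psi$ along $S^1$. It extends to a
$C^\infty$ foliation of $D^2\times S^1\times\TT$, transverse to the boundary,
all of whose leaves meet the boundary.
\end{lem}

The use of two linked circles in the next proof also comes from \cite{T2} and
\cite{Mei}.

\begin{lem}\label{somefilling}
Every linear hole has a filling.
\end{lem}

\begin{proof}
We may assume $b=0$. The boundary foliation is then the suspension with
holonomy a translation $T$ along $\partial D^2$ and trivial holonomy along
$S^1$. By fragmentation, $T$ is a product in $\mathcal D$ of diffeomorphisms
supported in proper arcs. The group of compactly supported $C^\infty$
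diffeomorphisms of an open interval is perfect \cite{T1}. Hence
$T=\varphi_1\cdots\varphi_m$, where each $\varphi_j$ is a non-trivial
commutator of two diffeomorphisms supported in a common proper arc.

Remove $m$ disks from $D^2$. Over the product of what remains with $S^1$, take
the suspension with holonomy $\varphi_j$ around the $j$-th disk and trivial
holonomy along $S^1$. Each leaf of a suspension covers the base, and so meets
the outer boundary. We are thus reduced to the case of a solid torus
$V=D^2\times S^1$ with trivial holonomy along the longitude $\ell$ and with
holonomy $\varphi=[\alpha,\beta]\neq{\rm id}$ along the meridian, where
$\alpha$ and $\beta$ are supported in a proper closed arc.

Choose $\psi=[\alpha',\beta']\neq{\rm id}$, with $\alpha'$ and $\beta'$
supported in a closed arc disjoint from the first one. Then $\varphi$ and
$\psi$ commute. Let $V_0$ be a thin tubular neighborhood of the core of $V$,
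and let $V_1$ be a thin tubular neighborhood of a small circle linking $V_0$
once. The first homology group of $V\sm\Int(V_0\cup V_1)$ is free abelian on
$\ell$ and the meridians $\mu_0$, $\mu_1$ of $V_0$, $V_1$. The meridian of $V$
is homologous to $\mu_0$. With suitable orientations, the longitudes of $V_0$
and $V_1$ are homologous to $\ell+\mu_1$ and $\mu_0$.

Take the suspension of
$$\ell\mapsto{\rm id},\qquad\mu_0\mapsto\varphi,\qquad\mu_1\mapsto\psi.$$
It has the required holonomy on $\partial V$. The holonomies of the meridian
and the longitude are $(\varphi,\psi)$ on $\partial V_0$ and $(\psi,\varphi)$
on $\partial V_1$. Lemma \ref{meig} extends the foliation over $V_0\times\TT$
and $V_1\times\TT$. Every leaf in these two sets reaches the suspension, and
hence $\partial V\times\TT$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{filling}.}
Again assume $b=0$, and put $V=D^2\times S^1$. Let $V_1,V_2,V_3\subset V$ be
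tubular neighborhoods of the three components of the closure of the pure braid
$(s_1s_2^{-1})^3$, where $s_1,s_2$ are the standard generators of the braid
group. Put $X=V\sm\Int(V_1\cup V_2\cup V_3)$. The braid is pseudo-Anosov, so
$\Int X$ is hyperbolic of finite volume by Thurston's theorem \cite{O}.

The group $H_1(X)$ is free abelian on the longitude of $V$ and the meridians
$\mu_j$ of the $V_j$, and the meridian of $V$ is homologous to
$\mu_1+\mu_2+\mu_3$. Choose {\em non-zero} rational numbers $a_j$ with
$a_1+a_2+a_3=a$. There is a closed $1$-form $\eta$ on $X$ with rational periods
that equals $a\,du$ near $\partial V$ and has the form
$a_j\,du+b_j\,d\lambda$ near $\partial V_j$. Foliate $X\times\TT$ by the kernel
of $dt-\eta$. The leaves are finite covers of $X$, and the sets $V_j\times\TT$
become linear holes. Fill these three holes by Lemma \ref{somefilling}. We
obtain a filling of $V\times\TT$.

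Let $R$ be one of its leaves. It is a union of finite covers of $X$ and of
leaves in the $V_j\times\TT$, glued along tori. Each of these tori is
$\pi_1$-injective in the adjacent cover of $X$. It is also $\pi_1$-injective on
the other side, whatever the leaves there may be. Indeed, its fundamental group
is the kernel of the class of $dt-a_j\,du-b_j\,d\lambda$ on
$\pi_1(\partial V_j\times\TT)=\Z^3$. Since $a_j\neq0$, this kernel meets the
subgroup generated by $\mu_j$ trivially. Hence it injects into
$\pi_1(V_j\times\TT)$, and therefore into the fundamental group of any leaf in
$V_j\times\TT$ that contains the torus.

So $\pi_1(R)$ is the fundamental group of a graph of groups, and the tori of
$\partial R$, which lie in covers of $X$, are $\pi_1$-injective in $R$.
Consider a conjugate of one of their groups. It is a cusp subgroup of the
stabilizer $G_x$ of a vertex $x$ of the Bass--Serre tree that corresponds to a
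cover of $X$. The cusp subgroups of that cover form a malnormal family, so a
non-trivial element $y$ of this conjugate fixes no edge at $x$. Thus $y$
determines $x$, and $y$ lies in only one cusp subgroup of $G_x$. It follows
that the boundary subgroups of $\pi_1(R)$ form a malnormal family, and $R$ is a
malnormal piece. \hfill$\Box$

\end{document}
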